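\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{df}[thm]{Definition}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\one}{\mathbf{1}}
\numberwithin{equation}{section}

\begin{document}
\title{Aging response and equilibrium overlaps\\ in short-range spin glasses}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Franz, M\'ezard, Parisi and Peliti argued that the fluctuation-dissipation ratio of an aging short-range spin glass equals the distribution function of its equilibrium overlap. This relation is proved for the Gaussian short-range mixed $p$-spin models on $\Z^d$, in every dimension and at every positive temperature, with the correlation measured in an arbitrarily large window and the response integrated over the past. It follows from an exact formula valid in each finite window. No stability or scaling hypothesis is made on the dynamics. For the unperturbed nearest-neighbor Edwards-Anderson model, the first moment of the relation is proved. As a consequence, the thermoremanent response of that model persists at large ages if and only if the Gibbs states of its metastate are non-trivial mixtures of pure states.
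\end{abstract}

\section{Introduction}

This paper concerns the dynamics of Ising spin glasses after a quench. The models are the following. To each finite nonempty $A\subset\Z^d$ attach a number $c_A\geq0$, with $c_{A+x}=c_A$ and
\begin{equation}\label{eq:K}
K:=\sum_{A\ni0}|A|\,c_A^2<\infty\ .
\end{equation}
On the torus $\Lambda_n=(\Z/n\Z)^d$, which has $N=n^d$ sites, the Hamiltonian is
\begin{equation}\label{eq:H}
H_n(\sigma)=-\sum_{A}J_A\sigma_A\ ,\qquad J_A=c_Ag_A\ ,\qquad \sigma_A=\prod_{x\in A}\sigma_x\ .
\end{equation}
The sum runs over the sets with $c_A>0$ and $\ell^\infty$-diameter less than $n/2$, taken modulo translations by $n\Z^d$. The $g_A$ are independent standard Gaussians. The Gibbs measure at $\beta\in(0,\infty)$ is $G_n=e^{-\beta H_n}/Z_n$, with average $\langle\cdot\rangle_n$.

The {\it Edwards-Anderson (EA) model} has $c_A=1$ on nearest-neighbor edges, $c_A=h\geq0$ on single sites, and no other term. We call a model {\it mixed} if $c_A>0$ for all $A$, and {\it even mixed} if $c_A>0$ exactly when $|A|$ is even. Short-range models of this kind are studied in \cite{NRS}. They include the EA model with additional multi-spin terms that are as weak and as rapidly decaying as one likes.

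The order parameter of a spin glass is the law of the overlap $q$ of two equilibrium configurations. Experiments, however, are done far from equilibrium. They give access to the autocorrelation $C(t,s)$ and to the response $R(t,s)$ at time $t$ to a field applied at time $s$. Following Cugliandolo and Kurchan \cite{CK93,CK94}, one writes $R=\beta X\,\partial_sC$ and calls $X$ the {\it fluctuation-dissipation ratio}. The central prediction linking the two descriptions is that, for short-range systems at large times, $X$ is a function of $C$ given by
\begin{equation}\label{eq:FMPP}
X(C)=\PP(q<C)\ ,
\end{equation}
with $|q|$ in place of $q$ if there is spin-flip symmetry. This relation is the basis for extracting the order parameter from aging simulations \cite{MPRR,Janus} and experiments \cite{HO}.

Franz, M\'ezard, Parisi and Peliti \cite{FMPP1,FMPP2} derived \eqref{eq:FMPP} by adding weak random $p$-spin terms to the Hamiltonian and comparing moments. Their derivation assumes that the limit $X(C)$ exists, that $C(t,0)\to0$, that the free energy is regular in the perturbation, and that multi-spin responses factorize uniformly in time. Removing the perturbation requires, in addition, a static and a dynamic stability hypothesis. Local versions of the relation were discussed in \cite{CCCK,Parisi}, and the comparison with overlaps in boxes in \cite{Berthier}. To our knowledge, no form of \eqref{eq:FMPP} has been proved for a finite-dimensional spin glass at arbitrary temperature.

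We prove \eqref{eq:FMPP} for all mixed and even mixed models, for every $d$ and $\beta$ (Theorem~\ref{thm:FMPP}). The ratio is defined in a window $W$. It compares the response accumulated while the autocorrelation of the window is at level $C$ with the net change of the autocorrelation across that level. Its long-time limit is computed exactly for every finite $W$, and \eqref{eq:FMPP} follows as $W\to\Z^d$. For the EA model itself we prove the first moment of the relation. This is enough to show that long-term memory in the response is equivalent to replica symmetry breaking in the metastate (Theorem~\ref{thm:EA}).

Two limitations should be stated. The window is enlarged after the long-time limit, so we do not prove the version of \eqref{eq:FMPP} in which $C(t,s)$ is averaged over the whole sample first. We also do not obtain the higher moments for the unperturbed EA model.

The overall plan, which is to equilibrate the free energy and then integrate by parts in the couplings, is that of \cite{FMPP2}. The equilibration of the free energy goes back to Holley \cite{Holley} for systems without disorder. In place of regularity of the free energy we use the log-concavity of the law of the couplings given a Gibbs sample. That property is due to Aronow and Lopatto; see the account in \cite{CHI}, and \cite{BM,LR} for other uses. In place of factorization we use an exact identity for the discrete gradient of a function on the window.

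Sections~\ref{sec:def} and \ref{sec:prelim} contain the definitions and the estimates on one-time quantities. The main results are in Section~\ref{sec:main}. Section~\ref{sec:MF} identifies the step that uses finite dimensionality, and that step is carried out in Section~\ref{sec:proof}. Appendix~\ref{app:A} allows non-Gaussian and non-random interactions to be added, for almost all values of the $c_A$. Appendix~\ref{app:B} treats bounded time differences.

\section{Definitions}\label{sec:def}

\subsection{Metastates and overlaps}

Extend couplings and configurations periodically to $\Z^d$. By tightness, the pair $(J,G_n)$ converges in law along a subsequence to a pair $(J,\Gamma)$, where $\Gamma$ is a random probability measure on $\{-1,+1\}^{\Z^d}$. The conditional law of $\Gamma$ given $J$ is a {\it metastate} \cite{AW,NS}. We fix any such subsequence. The symbol $\lim_{t,n}$ means that $t\to\infty$ and $n\to\infty$ along it, with no relation imposed between the two. The aging regime, in which $n$ is sent to infinity first, is included.

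Let $\sigma,\sigma'$ be independent samples from $\Gamma$, and write $\sigma\sigma'$ for their sitewise product. The overlap in a finite window $W$ is
$$
q_W=\frac1{|W|}\sum_{y\in W}\sigma_y\sigma'_y\ .
$$
The law of $(J,\sigma,\sigma')$ is translation invariant. As in the construction of the overlap array in \cite[Section 3]{AD}, the ergodic theorem shows that $q_W$ converges almost surely to a limit $q$ when $W\to\Z^d$ along centered cubes.

For finite-range models, $\Gamma$ is almost surely a Gibbs state for $J$. We write $\Gamma=\int\rho\,m_\Gamma(d\rho)$ for its decomposition into pure states, which is obtained by conditioning on the tail field $\mathcal T$. We will use coupling covariance \cite{AW} in the following form. Let $\Delta=(\Delta_A)$ be supported on finitely many sets with $c_A>0$, and let $\Gamma^\Delta$ be the probability measure proportional to $\exp(\beta\sum_A\Delta_A\sigma_A)\,\Gamma$. Then
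\begin{equation}\label{eq:cov}
\text{the law of }(J+\Delta,\Gamma^\Delta)\text{ is absolutely continuous with respect to that of }(J,\Gamma)\ .
\end{equation}
Indeed, this holds on all large tori with the same Gaussian density, and it passes to the limit.

\subsection{Dynamics and response}

The dynamics is the heat-bath Glauber dynamics on $\Lambda_n$. The initial configuration $\sigma(0)$ is uniform and independent of $J$. Each site has a Poisson clock of rate one. When the clock at $x$ rings, $\sigma_x$ is resampled with mean $\tanh\beta h_x$, where
$$
h_x=\sum_{A\ni x}J_A\sigma_{A\setminus x}\ .
$$
Paths are right-continuous. The semigroup is denoted by $P_t$, and $\E$ averages over all randomness. Define
$$
M_x(s)=\beta\sum_{u\leq s}\big(\sigma_x(u)-\tanh\beta h_x(u)\big)\ ,
$$
where the sum is over the ring times at $x$. Integrals against $dM_x$ or $d\sigma_x$ are finite sums, so their integrands need not be adapted.

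The log-likelihood of one update is $\beta h_x\sigma_x-\log2\cosh\beta h_x$, and its derivative in $h_x$ is the jump of $M_x$. Therefore the response of $\sigma_x(t)$ to a field acting at $x$ at time $s$ is
$$
R(t,s)\,ds=\E\big[\sigma_x(t)\,dM_x(s)\big]\ .
$$
This is the representation of Chatelain \cite{Chatelain} and Ricci-Tersenghi \cite{RT}. In the same way, suppose that $J_A$ is replaced by $J_A+\varepsilon$ during the interval $(s,t]$. The derivative of $\E\sigma_A(t)$ at $\varepsilon=0$ is then
\begin{equation}\label{eq:chi}
\chi_A(t,s)=\E\Big[\sigma_A(t)\sum_{x\in A}\int_s^t\sigma_{A\setminus x}(u)\,dM_x(u)\Big]\ .
\end{equation}
The same formula holds conditionally on $J$, and the derivative is bounded by $2\beta|A|(t-s)$.

\subsection{The fluctuation-dissipation ratio of a window}

Fix a finite $W\subset\Z^d$, viewed as a subset of $\Lambda_n$ for large $n$. For $s\leq t$ put
$$
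\xi_y(t,s)=\sigma_y(t)\sigma_y(s)\ ,\qquad
C_W(t,s)=\frac1{|W|}\sum_{y\in W}\xi_y(t,s)\ ,\qquad
C^x_W(t,s)=\frac1{|W|}\sum_{y\in W\setminus x}\xi_y(t,s)\ .
$$
When the spin at $x\in W$ flips at time $s$, the autocorrelation $C_W(t,s)$ jumps between the two values $C^x_W(t,s)\pm1/|W|$. We call the midpoints between consecutive possible values of $C_W$ the {\it levels} of $W$.

\begin{df}\label{df:X}
The fluctuation-dissipation ratio of $W$ at level $C$ and age $t$ is
$$
X_W(C;t)=\frac{\displaystyle\sum_{x\in W}\E\int_0^t 1\{C^x_W(t,s)=C\}\ \sigma_x(t)\,dM_x(s)}
{\displaystyle\beta\sum_{x\in W}\E\int_0^t 1\{C^x_W(t,s)=C\}\ \sigma_x(t)\,d\sigma_x(s)}\ ,
$$
whenever the denominator is nonzero. For $C>0$, the ratio $X^{\rm ev}_W(C;t)$ is defined by replacing both indicators with $1\{C^x_W=C\}-1\{C^x_W=-C\}$.
\end{df}

Thus $X_W$ is the quotient of $R\,ds$ by $\beta\,\partial_sC\,ds$, both being integrated over the times at which the window is at level $C$. The ratio $X^{\rm ev}_W$ does the same for $|C_W|$.

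It is useful to allow more general weights. For $F:\{-1,+1\}^W\to\mathbb R$, let $\partial_xF$ be half the difference between the values of $F$ at $\xi_x=+1$ and at $\xi_x=-1$. Define
\begin{align}
\RR_t(F)&=\sum_{x\in W}\E\int_0^t\partial_xF(\xi(t,s))\ \sigma_x(t)\,dM_x(s)\ ,\label{eq:R}\\
\DD_t(F)&=\sum_{x\in W}\E\int_0^t\partial_xF(\xi(t,s))\ \sigma_x(t)\,d\sigma_x(s)=F(\one)-\E F(\xi(t,0))\ .\label{eq:D}
\end{align}
Here $\one$ is the configuration with all entries $+1$. The last equality holds because the sum telescopes over the jumps of $s\mapsto F(\xi(t,s))$. We expand $F$ as $F(\xi)=\sum_{A\subset W}\widehat F(A)\,\xi_A$.

\section{Preliminary results}\label{sec:prelim}

Write $S(\cdot\,|\,\cdot)$ for relative entropy, and let $\mu_t$ be the law of $\sigma(t)$ given $J$ and $\sigma(0)$. Set
$$
e(t,n)=\frac1N\,\E\,S(\mu_t\,|\,G_n)\ .
$$
This is $\beta$ times the excess free energy per site at age $t$.

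\begin{thm}\label{thm:relax}
Under \eqref{eq:K}, $e(t,n)\to0$ as $\min(t,n)\to\infty$. If the model has finite range, then $e(t,n)=O\big((\log t)^{-1/d}+n^{-1}\big)$ for $t\geq2$.
\end{thm}

\noindent The proof is postponed to Section~\ref{sec:proof}.

Let $\sigma^*$ be a sample from $G_n$, independent of $\sigma(0)$ given $J$. By the chain rule, the law of $(J,\sigma(0),\sigma(t))$ has relative entropy $Ne(t,n)$ with respect to the law of $(J,\sigma(0),\sigma^*)$. Both laws are translation invariant. We draw two consequences, using each time that relative entropy decreases under maps.

We also use the entropy inequality $\lambda Q(\Phi)\leq S(Q|P)+\log P(e^{\lambda\Phi})$. If $\log P(e^{\lambda(\Phi-P\Phi)})\leq\lambda^2v/2$ for all real $\lambda$, optimizing in $\lambda$ gives
\begin{equation}\label{eq:transport}
|Q(\Phi)-P(\Phi)|\leq\sqrt{2v\,S(Q|P)}\ .
\end{equation}

The first consequence concerns the gauge-invariant variables $\tau_A(t)=g_A\sigma_A(t)$ and $\tau^*_A=g_A\sigma^*_A$.

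\begin{lem}\label{lem:tau}
Let $\varphi$ depend on $m$ coordinates of $\tau$ and be $1$-Lipschitz for the Euclidean norm. Then
$$
|\E\varphi(\tau(t))-\E\varphi(\tau^*)|\leq\sqrt{2m\,e(t,n)}\ .
$$
\end{lem}

\begin{proof}
View $Z_n$ as a function of $g$. For any $\eta\in\{-1,+1\}^{\Lambda_n}$, the map $(g_A)\mapsto(\eta_Ag_A)$ preserves both $Z_n$ and the Gaussian measure. Summing over the value of $\sigma^*$, we find that the law $P$ of $\tau^*$ has density proportional to
$$
\exp\Big(-\frac12|\tau|^2+\beta\sum_Ac_A\tau_A-\log Z_n(\tau)\Big)\ .
$$
Since $\log Z_n$ is convex, the Hessian of minus the log-density is at least the identity. The Bakry-\'Emery criterion and the Herbst argument \cite[Chapter 5]{BGL} then give
\begin{equation}\label{eq:herbst}
\log P(e^{\lambda(\Phi-P\Phi)})\leq\lambda^2\ell^2/2\qquad\text{for every $\ell$-Lipschitz $\Phi$.}
\end{equation}
Let $\Phi$ be the average of the $N$ translates of $\varphi$. Each coordinate enters at most $m$ of them, so $\Phi$ is $\sqrt{m/N}$-Lipschitz by the Cauchy-Schwarz inequality. The law $Q$ of $\tau(t)$ satisfies $S(Q|P)\leq Ne(t,n)$. The claim follows from \eqref{eq:transport} and translation invariance.
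\end{proof}

The second consequence evaluates the denominator in Definition~\ref{df:X}.

\begin{lem}\label{lem:forget}
For every $F$, $\ \lim_{t,n}\DD_t(F)=F(\one)-\widehat F(\emptyset)$.
\end{lem}

\begin{proof}
The product $\sigma(0)\sigma^*$ is uniform on $\{-1,+1\}^{\Lambda_n}$. Hence the law of $\xi(t,0)$ has relative entropy at most $Ne(t,n)$ with respect to the uniform measure. For nonempty $A\subset W$, the function $\Phi(\xi)=N^{-1}\sum_x\xi_{A+x}$ has uniform mean zero, and it changes by at most $2|A|/N$ when one coordinate is flipped. By the bounded differences inequality, \eqref{eq:transport} applies with $v=|A|^2/N$. Thus
$$
|\E\,\xi_A(t,0)|\leq|A|\sqrt{2e(t,n)}\ .
$$
Now use \eqref{eq:D} and Theorem~\ref{thm:relax}.
\end{proof}

\section{Main Results}\label{sec:main}

\subsection{The fluctuation-dissipation ratio and the overlap}

We start with an identity that holds for every model satisfying \eqref{eq:K}. Call $F$ {\it admissible} if $c_A>0$ for each nonempty $A$ with $\widehat F(A)\neq0$.

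\begin{thm}\label{thm:sum}
For every $\beta>0$ and every admissible $F$,
\begin{equation}\label{eq:sum}
\lim_{t,n}\RR_t(F)=\beta\big(F(\one)-\E F(\sigma\sigma')\big)\ .
\end{equation}
More precisely, for all $t$ and all $n>2\,{\rm diam}\,W$,
\begin{equation}\label{eq:rate}
\Big|\RR_t(F)-\beta\big(F(\one)-\E\langle F(\sigma\sigma')\rangle_n\big)\Big|
\leq\sqrt{2e(t,n)}\sum_{A\neq\emptyset:\ \widehat F(A)\neq0}\frac{|\widehat F(A)|}{c_A}\ ,
\end{equation}
where $\sigma,\sigma'$ inside the bracket are independent samples from $G_n$.
\end{thm}

\begin{proof}
The expression inside the absolute value in \eqref{eq:rate} is linear in $F$ and vanishes on constants. It is therefore enough to take $F=\xi_A$ with $c_A>0$. In that case $\partial_xF=0$ for $x\notin A$, while for $x\in A$,
$$
\partial_xF(\xi(t,s))\,\sigma_x(t)=\sigma_A(t)\,\sigma_{A\setminus x}(s)\ .
$$
Comparing \eqref{eq:R} with \eqref{eq:chi} shows that $\RR_t(\xi_A)=\chi_A(t,0)$. In words, the weighted response to single-site fields equals the response to a permanent change of $J_A$.

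The initial configuration does not depend on $J$, so Gaussian integration by parts gives
\begin{equation}\label{eq:ibp1}
\RR_t(\xi_A)=\E\,\frac{\partial}{\partial J_A}\mu_t(\sigma_A)=\frac1{c_A}\,\E\,\tau_A(t)\ .
\end{equation}
In equilibrium the same computation reads
\begin{equation}\label{eq:ibp2}
\beta\big(1-\E\langle\sigma_A\rangle_n^2\big)=\E\,\frac{\partial}{\partial J_A}\langle\sigma_A\rangle_n=\frac1{c_A}\,\E\,\tau^*_A\ .
\end{equation}
Since $\langle\sigma_A\rangle_n^2=\langle F(\sigma\sigma')\rangle_n$, Lemma~\ref{lem:tau} with $\varphi=\tau_A$ proves \eqref{eq:rate}. Theorem~\ref{thm:relax} and the convergence of $G_n$ to $\Gamma$ then give \eqref{eq:sum}.
\end{proof}

For finite-range models the right-hand side of \eqref{eq:rate} is $O((\log t)^{-1/(2d)}+n^{-1/2})$.

We now take $F$ to be a threshold function. Let $u_W$ denote the average of $|W|$ independent symmetric signs.

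\begin{thm}\label{thm:FMPP}
Let $d\geq1$ and $\beta>0$.
\begin{enumerate}
\item If $c_A>0$ for all nonempty $A\subset W$, then at every level $C$ of $W$,
$$
\lim_{t,n}X_W(C;t)=\frac{\PP(q_W<C)}{\PP(u_W<C)}\ .
$$
If $c_A>0$ for all nonempty $A\subset W$ of even size, then at every level $C>0$,
$$
\lim_{t,n}X^{\rm ev}_W(C;t)=\frac{\PP(|q_W|<C)}{\PP(|u_W|<C)}\ .
$$
\item Let $W\to\Z^d$ along centered cubes, and choose levels $C^{(W)}\to C\in(0,1)$. For a mixed model, if $C$ is not an atom of $q$, then
$$
\lim_{W\to\Z^d}\ \lim_{t,n}X_W(C^{(W)};t)=\PP(q<C)\ .
$$
For an even mixed model, the same holds with $X^{\rm ev}_W$ and $|q|$.
\end{enumerate}
\end{thm}

\begin{proof}
Let $k=C|W|$. This is an integer with $|k|<|W|$ and with the parity of $|W|-1$. In particular $\sum_{y\in W}\xi_y$ never equals $k$. For $F=1\{\sum_y\xi_y>k\}$ we have
$$
\partial_xF=\frac12\,1\Big\{\sum_{y\in W\setminus x}\xi_y=k\Big\}\ .
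$$
Therefore $X_W(C;t)=\RR_t(F)/(\beta\DD_t(F))$. The function $F$ is admissible by assumption, and $F(\one)=1$. By Theorem~\ref{thm:sum}, $\RR_t(F)\to\beta\,\PP(q_W<C)$. By Lemma~\ref{lem:forget}, $\DD_t(F)\to\PP(u_W<C)$, which is positive. This proves the first formula.

For the second, take $k>0$ and $F=1\{|\sum_y\xi_y|>k\}$. This function is even, so only sets of even size occur in its expansion. Moreover $2\partial_xF$ is the difference of indicators in Definition~\ref{df:X}. The same two results apply.

For part 2, note that $q_W\to q$ almost surely and $u_W\to0$ in probability.
\end{proof}

Several properties that are usually postulated for the ratio follow. In these models its limit exists outside a countable set of values of $C$, lies in $[0,1]$, and is nondecreasing in $C$. In particular, the effective temperature $1/(\beta X)$ is never below that of the bath.

\subsection{Long-term memory and pure states in the EA model}

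In the EA model, let $A$ be an edge if $h=0$ and a single site if $h>0$. Define
$$
\bar q=\E\,\Gamma(\sigma_A)^2\ ,\qquad q_{\rm EA}=\E\int m_\Gamma(d\rho)\,\rho(\sigma_A)^2\ .
$$
These are the mean overlap of two replicas and the mean self-overlap of a pure state. They refer to edge overlaps if $h=0$ and to spin overlaps if $h>0$. We say that $\Gamma$ is {\it trivial} if it is pure or, when $h=0$, the equal mixture of a pure state and its spin flip.

In a thermoremanent experiment, the perturbation acts from the quench up to the age $t$. It is then switched off, and the system is observed a time $u$ later. The resulting response is
$$
\chi^{\rm TRM}(t,u)=\chi_A(t+u,0)-\chi_A(t+u,t)\ .
$$

\begin{thm}\label{thm:EA}
For the EA model, for every $d\geq1$, $\beta>0$ and $h\geq0$,
\begin{equation}\label{eq:two}
\lim_{t,n}\chi_A(t,0)=\beta(1-\bar q)\ ,\qquad
\lim_{u\to\infty}\lim_{t,n}\chi_A(t+u,t)=\beta(1-q_{\rm EA})\ .
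\end{equation}
Consequently
$$
\lim_{u\to\infty}\lim_{t,n}\chi^{\rm TRM}(t,u)=\beta\,(q_{\rm EA}-\bar q)\geq0\ .
$$
This limit is zero if and only if $\Gamma$ is almost surely trivial.
\end{thm}

\begin{proof}
The first limit in \eqref{eq:two} is Theorem~\ref{thm:sum} for $F=\xi_A$. The second is proved in Appendix~\ref{app:B}. Next,
$$
q_{\rm EA}-\bar q=\E\int m_\Gamma(d\rho)\,\big(\rho(\sigma_A)-\Gamma(\sigma_A)\big)^2\ ,
$$
and this vanishes when $\Gamma$ is almost surely trivial.

Conversely, suppose that it vanishes. Let $\mathcal E$ be the set of all edges if $h=0$ and of all sites if $h>0$. The law of $(J,\Gamma)$ is invariant under translations and permutations of the axes. Hence, almost surely,
\begin{equation}\label{eq:star}
\rho(\sigma_B)=\Gamma(\sigma_B)\quad\text{for all $B\in\mathcal E$ and $m_\Gamma$-almost all $\rho$.}
\end{equation}
We transfer this property to locally modified couplings, as in the local stability argument of \cite[Theorem 4.1]{AD}. By \eqref{eq:cov}, almost surely \eqref{eq:star} holds for $\Gamma^\Delta$, simultaneously for all rational $\Delta$ with finite support in $\mathcal E$. The measure $m_{\Gamma^\Delta}$ is the image under $\rho\mapsto\rho^\Delta$ of a measure equivalent to $m_\Gamma$. So for $m_\Gamma$-almost every $\rho$, the functions
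$$
\Delta\mapsto\log\rho\big(e^{\beta\sum_B\Delta_B\sigma_B}\big)
\qquad\text{and}\qquad
\Delta\mapsto\log\Gamma\big(e^{\beta\sum_B\Delta_B\sigma_B}\big)
$$
have the same gradient at every such $\Delta$. On any finite set of coordinates they are smooth and vanish at $0$, so they coincide. It follows that $(\sigma_B)_{B\in\mathcal E}$ has the same law under $\rho$ and under $\Gamma$.

If $h>0$, this says that $\rho=\Gamma$. If $h=0$, the edge variables determine $\sigma$ up to a global sign, and $\Gamma$ inherits flip symmetry from the $G_n$. Thus $\Gamma$ is the average of $\rho$ and its flip.
\end{proof}

\section{Relation to mean-field models}\label{sec:MF}

Neither \eqref{eq:herbst} nor the identities \eqref{eq:ibp1} and \eqref{eq:ibp2} involve the lattice. Consider any finite system of the form \eqref{eq:H}, with Gibbs measure $G$. Applying \eqref{eq:transport} to all linear functions of $\tau$ gives
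\begin{equation}\label{eq:general}
\sum_Ac_A^2\Big(\chi_A(t,0)-\beta\big(1-\E\langle\sigma_A\rangle^2\big)\Big)^2\leq2\,\E\,S(\mu_t\,|\,G)\ .
\end{equation}
In a mean-field model with a $p$-spin term, all sets of size $p$ contribute equally, and their variances add up to a quantity of order $N$. Inequality \eqref{eq:general} then bounds the discrepancy between the dynamic and static $p$-spin susceptibilities by a constant times the square root of the excess free energy per site.

What distinguishes finite dimensions is Theorem~\ref{thm:relax}. Mean-field dynamics can remain at a free energy density above the equilibrium one on all time scales that do not grow with $N$. This is the mechanism by which \eqref{eq:FMPP} fails in the solution of the spherical $p$-spin model proposed in \cite{CK93}. On $\Z^d$ the mechanism is excluded because a large block interacts weakly with its complement, relative to its volume.

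\section{Proof of Theorem~\ref{thm:relax}}\label{sec:proof}

We show that the relative entropy is bounded by a multiple of its rate of decrease, up to an error that is small compared with $N$. For $B\subset\Lambda_n$ write
$$
S_B(\mu|\pi)=\int S\big(\mu(\cdot\,|\sigma_{B^c})\,\big|\,\pi(\cdot\,|\sigma_{B^c})\big)\,d\mu\ ,
$$
and put $S_x=S_{\{x\}}$ and $G=G_n$.

\medskip
\noindent{\it Reduction to blocks.} Fix $L\leq n$ and partition $\Lambda_n$ into boxes whose sides lie in $[L,2L)$. A set $A$ in \eqref{eq:H} is {\it crossing} if it meets more than one box. Let $G^0$ be the Gibbs measure with the crossing terms removed. It is a product of measures $G^0_B$ on the boxes. Put
$$
V=\beta\sum_{A\text{ crossing}}J_A\sigma_A\ ,\qquad
V_B=\beta\sum_{\substack{A\text{ crossing}\\ A\cap B\neq\emptyset}}J_A\sigma_A\ ,\qquad
U=\sum_B\big(V_B-G^0_BV_B\big)\ ,
$$
where $G^0_B$ averages over the spins in $B$ only. For any probability measure $\mu$, tensorization of entropy gives
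$$
S(\mu|G)\leq S(\mu|G^0)+2\max|V|\leq\sum_BS_B(\mu|G^0)+2\max|V|\ .
$$
By Jensen's inequality,
$$
S_B(\mu|G^0)=S_B(\mu|G)+\mu\big(V_B-\log G^0_Be^{V_B}\big)\leq S_B(\mu|G)+\mu\big(V_B-G^0_BV_B\big)\ .
$$
Hence
\begin{equation}\label{eq:blocks}
S(\mu|G)\leq\sum_BS_B(\mu|G)+2\max|V|+\max|U|\ .
\end{equation}

\noindent{\it Reduction to sites.} Let $\omega_B(\sigma)$ be the oscillation of $\beta H_n$ when the spins in $B$ vary and the others are held fixed. Choose $M\geq(2L)^d$. Fix $\sigma_{B^c}$ and let $\pi=G(\cdot\,|\sigma_{B^c})$.

If $\omega_B\leq M$, the largest and smallest weights of $\pi$ have ratio at most $e^M$. Then, for $f\geq0$,
$$
{\rm Ent}_\pi f\leq e^M\sum_{x\in B}\pi({\rm Ent}_xf)\ ,
$$
where ${\rm Ent}_x$ is the entropy under the conditional law of $\sigma_x$. This is the perturbation argument of Holley and Stroock \cite{HS87}. The inequality holds with constant $1$ for the uniform measure, and each term is an infimum over $a$ of the integral of the nonnegative function $f\log(f/a)-f+a$. Here $a$ is a constant on the left, and a function of the spins other than $\sigma_x$ on the right.

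If $\omega_B>M$, every probability measure has relative entropy at most $|B|\log2+\omega_B\leq2\omega_B$ with respect to $\pi$. Inserting the two cases in \eqref{eq:blocks}, we obtain, for every $\mu$,
\begin{equation}\label{eq:defective}
S(\mu|G)\leq e^M\sum_xS_x(\mu|G)+\Theta\ ,
\end{equation}
where
$$
\Theta=2\max|V|+\max|U|+2\max_\sigma\sum_B\omega_B\,1\{\omega_B>M\}\ .
$$

\noindent{\it Entropy production.} The generator is $\sum_x(\Pi_x-I)$, where $\Pi_x$ is the conditional expectation under $G$ given all spins but $\sigma_x$. Let $f=d\mu_t/dG$, which is positive for $t>0$. Since $\Pi_x\log f\leq\log\Pi_xf$,
$$
\frac d{dt}S(\mu_t|G)=\sum_xG\big((\Pi_xf-f)\log f\big)\leq-\sum_xS_x(\mu_t|G)\ .
$$
Together with \eqref{eq:defective}, this gives
\begin{equation}\label{eq:gronwall}
S(\mu_t|G)\leq\Theta+\exp(-te^{-M})\,\big(N\log2+2\beta\max|H_n|\big)\ .
\end{equation}

\noindent{\it The error term.} Below, $K_1,K_2,\dots$ denote constants that depend only on the model and on $\beta$. A centered Gaussian process indexed by $\{-1,+1\}^{\Lambda_n}$ with variances at most $v$ has expected maximum modulus at most $2\sqrt{vN}$. In particular $\E\max|H_n|\leq2\sqrt K\,N$.

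The fraction of translates of $A$ that are crossing is at most $d\,{\rm diam}(A)/L$. Therefore
$$
\frac1N\sum_{A\text{ crossing}}|A|^2c_A^2\leq\delta_L:=\sum_{A\ni0}|A|\,c_A^2\,\min\Big(1,\frac{d\,{\rm diam}(A)}L\Big)\ ,
$$
and $\delta_L\to0$ by \eqref{eq:K}. Given the non-crossing couplings, $V$ and $U$ are centered Gaussian processes. The coefficient of $g_A$ has modulus at most $\beta c_A$ in $V$ and at most $2\beta|A|c_A$ in $U$. It follows that
\begin{equation}\label{eq:UV}
\E\big(2\max|V|+\max|U|\big)\leq8\beta\sqrt{\delta_L}\,N\ .
\end{equation}

For a box $B$ and a nonempty $D\subset B$, let $Y_{B,D}(\sigma)=\sum_{A:\,A\cap B=D}J_A\sigma_A$. Then $\omega_B\leq2\beta\sum_D|Y_{B,D}|$. With $b=2^{(2L)^d}$, this yields
$$
\sum_B\omega_B\,1\{\omega_B>M\}\leq\frac1M\sum_B\omega_B^2\leq\frac{4\beta^2b}M\,|Y(\sigma)|^2\ ,
$$
where $|Y|$ is the Euclidean norm of the vector $(Y_{B,D})$. By the Cauchy-Schwarz inequality and \eqref{eq:K},
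$$
Y_{B,D}^2\leq K\sum_{A:\,A\cap B=D}\frac{g_A^2}{|A|}\ .
$$
Each $A$ meets at most $|A|$ boxes, so the linear map $g\mapsto Y(\sigma)$ has norm at most $\sqrt K$. Also $\E|Y(\sigma)|^2\leq KN$. Gaussian concentration and a union bound over the $2^N$ configurations give $\E\max_\sigma|Y(\sigma)|^2\leq K_1N$. With \eqref{eq:gronwall} and \eqref{eq:UV}, we conclude that for all $n\geq L$,
$$
e(t,n)\leq K_2\Big(\sqrt{\delta_L}+\frac bM+\exp(-te^{-M})\Big)\ .
$$
Choosing $L$, then $M$, then $t$ large proves the first assertion.

\medskip
\noindent{\it Finite range.} There are now $O(N/L)$ crossing terms. Bounding each by its absolute value replaces the right-hand side of \eqref{eq:UV} by $K_3N/L$. Moreover
$$
\omega_B\leq T_B:=2\beta\sum_{A\cap B\neq\emptyset}|J_A|\ ,
$$
and $T_B$ has mean and variance at most $K_4L^d$, where we may assume $K_4\geq2^d$. Take $M=2K_4L^d$. On the event $\{T_B>M\}$ we have $T_B\leq4(T_B-\E T_B)^2/M$, so $\E[T_B1\{T_B>M\}]\leq2$. Thus $\E\Theta\leq K_5N/L$.

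Finally, let $L$ be the largest integer not exceeding $n$ for which $e^M\leq\sqrt t$. Then \eqref{eq:gronwall} gives $e(t,n)\leq K_6(L^{-1}+e^{-\sqrt t})$, which is the stated rate. If there is no such $L\geq1$, then $t$ is bounded, and the claim holds because $e(t,n)\leq e(0,n)\leq K_7$. \qed

\appendix
\section{Other Hamiltonians}\label{app:A}

Gauge invariance is what allowed us to treat every temperature. Without it, the convexity argument of \cite{FMPP2} gives the relation for typical parameters. Add to \eqref{eq:H} a finite-range term $-\sum_AI_A\sigma_A$. The $I_A$ are uniformly bounded, independent of one another and of $g$, and have translation-invariant laws. They may be deterministic. This covers $\pm J$ couplings, ferromagnetic couplings and uniform fields.

The pressure $p_n=N^{-1}\E\log Z_n$ converges to a limit $p$. Indeed, cut the torus into cubes of side $L$ and leftover sites. The bound on $\E\max|V|$ shows that all limit points of $p_n$ are within $O(\sqrt{\delta_L}+1/L)$ of the pressure of one cube with free boundary. The function $p$ is convex in each $c_A$, all translates of $A$ being varied together.

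\begin{thm}
Suppose that $p$ is differentiable in each nonzero $c_A$ at the given parameters. Then \eqref{eq:sum} and Theorem~\ref{thm:FMPP} hold for the enlarged model.
\end{thm}

By convexity and Fubini's theorem, the hypothesis holds almost surely if the nonzero $c_A$, one for each translation class, are multiplied by independent uniform variables on $[1,2]$.

\begin{proof}
In Section~\ref{sec:proof}, the new term adds $O(N/L)$ to $V$ and $U$, $O(L^d)$ to $\omega_B$, and $O(N)$ to $H_n$. So $e(t,n)\to0$ still holds. Lemma~\ref{lem:forget} and the identities \eqref{eq:ibp1} and \eqref{eq:ibp2} are unchanged.

It remains to replace Lemma~\ref{lem:tau}. Apply the entropy inequality, at fixed disorder, to the function $\beta\sum_xg_{A+x}\sigma_{A+x}$. For every real $\lambda$ this gives
$$
\lambda\beta\,\E\tau_A(t)\leq e(t,n)+p_n(c_A+\lambda)-p_n(c_A)\ .
$$
The same inequality holds for $\tau^*_A$ without the term $e(t,n)$. Let $t,n\to\infty$, and then let $\lambda\to0$ from either side. Both $\beta\,\E\tau_A(t)$ and $\beta\,\E\tau_A^*$ converge to $\partial p/\partial c_A$. This proves \eqref{eq:sum}, and Theorem~\ref{thm:FMPP} follows as before.
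\end{proof}

\section{Bounded time differences}\label{app:B}

We prove the second limit in \eqref{eq:two}. That the fluctuation-dissipation theorem is recovered at bounded time differences was shown for Langevin dynamics in \cite{CDK}. The point here is to identify the limit in terms of the metastate.

By \eqref{eq:chi} and the Markov property, $\chi_A(t+u,t)=\E\,\varphi_u(J,\sigma(t))$, where
$$
\varphi_u(J,\sigma)=\frac{\partial}{\partial J_A}(P_u\sigma_A)(\sigma)\ .
$$
This function is gauge invariant, so it depends on $\tau$ only. Let $\varphi_{u,r}$ be the same function for the dynamics in the cube of radius $r$ around $A$, with free boundary. It depends on finitely many coordinates. It is also Lipschitz, because the first two derivatives of the log-likelihood of an update in the couplings are bounded.

Run the two dynamics with the same clocks and the same uniform variables. They agree on $A$ and its neighbors up to time $u$, unless a chain of successive rings at adjacent sites joins the boundary of the cube to that set. This event depends only on the clocks, and its probability tends to $0$ as $r\to\infty$. The integrand in \eqref{eq:chi} is bounded by $2\beta$ times the number of rings in $A$. Hence $\varphi_{u,r}-\varphi_u\to0$ as $r\to\infty$, uniformly in $J$, $\sigma$ and all tori large enough to contain the cube. Lemma~\ref{lem:tau} and Theorem~\ref{thm:relax} now give
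$$
\lim_{t,n}\big(\chi_A(t+u,t)-\E\langle\varphi_u\rangle_n\big)=0\ .
$$
Differentiating the identity $\langle P_u\sigma_A\rangle_n=\langle\sigma_A\rangle_n$ in $J_A$ yields
$$
\langle\varphi_u\rangle_n=\beta\big(1-\langle\sigma_A\,P_u\sigma_A\rangle_n\big)\ .
$$
The function $P_u\sigma_A$ has the same local approximation. Therefore
\begin{equation}\label{eq:stat}
\lim_{t,n}\chi_A(t+u,t)=\beta\big(1-\E\,\Gamma(\sigma_A\,P_u\sigma_A)\big)\ ,
\end{equation}
where $P_u$ is now the infinite-volume semigroup, with generator $\mathcal L$.

The last step is the $L^2$ ergodic theorem of Holley and Stroock \cite{HS76}, whose proof we recall. Every Gibbs state is reversible for $P_u$, and $f_u=P_u\sigma_A$ has summable single-site oscillations \cite[Chapters I and IV]{Liggett}. By the spectral theorem, $f_u$ converges in $L^2(\Gamma)$ to some $f$, and
$$
\sum_x\Gamma\big((f_u-\Pi_xf_u)^2\big)=-\Gamma(f_u\,\mathcal Lf_u)\longrightarrow0\ .
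$$
So $f$ is almost surely unchanged by each single spin flip, and it has a tail-measurable version. If $E\in\mathcal T$ has positive measure, then $\Gamma(\cdot\,|E)$ is a Gibbs state and is thus stationary. This gives $\Gamma(1_Ef)=\Gamma(1_E\sigma_A)$. We conclude that $f=\Gamma(\sigma_A|\mathcal T)$, and so
$$
\lim_{u\to\infty}\Gamma(\sigma_A\,P_u\sigma_A)=\Gamma(f^2)=\int m_\Gamma(d\rho)\,\rho(\sigma_A)^2\ .
$$
Dominated convergence in \eqref{eq:stat} completes the proof.

\end{document}
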